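\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rems}[subsection]{Remarks}

\newcommand{\Fq}{{\mathbb{F}_q}}
\newcommand{\Fl}{{\mathbb{F}_\ell}}
\newcommand{\Fqbar}{{\overline{\mathbb{F}}_q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\W}{\mathbb{W}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\tensor}{\otimes}
\DeclareMathOperator{\ord}{ord}
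\DeclareMathOperator{\rk}{Rank}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\St}{St}

\begin{document}
\title[Non-vanishing of twists over function fields]{Characters of large order,
\\non-vanishing of twisted $L$-functions,
\\and ranks over cyclotomic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M38, 11G40; Secondary 11G10, 11R60, 14F20, 14G10}
\maketitle

\section{Introduction}

\subsection{}
Let $\pi$ be a unitary cuspidal automorphic representation of
$\mathrm{GL}_r$ over $\Q$ or over $\Fq(t)$.  The twists of its
$L$-function by Dirichlet characters form a family with unitary
symmetry, and the density conjecture of Katz and Sarnak \cite{KS}
predicts that the central value of the twist is non-zero for 100\% of
the characters.  For the $L$-function of an abelian variety, such a
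statement limits the growth of the Mordell-Weil group in cyclotomic
extensions.

Over $\Q$ it is already hard to find one non-vanishing twist.  This
was done for $r=3$ by Luo \cite{Luo} and for $r=4$ by
Radziwi{\l}{\l} and Yang \cite{RY}; in higher rank there are results
for special $\pi$, such as those of \cite{DJR}.  More is known for
elliptic curves.  Building on Rohrlich's work \cite{Roh}, Chinta
\cite{Chi} showed that the twist by a character of large prime
conductor $P$ does not vanish if the order of the character exceeds
$P^{7/8+\epsilon}$, and Dasgupta and Khan \cite{DK} have lowered the
exponent.

Over $\Fq(t)$, monodromy arguments apply in any rank provided the
constant field is allowed to grow (\cite{U1}, \cite{HKR}).  With $q$
fixed, twists by characters of small order can vanish infinitely often
(\cite{Li}, \cite{CDLL}), and the strongest non-vanishing results
concern the trivial representation.  David, Florea, and Lal\'\i n
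\cite{DFL} obtain a positive proportion among characters of a fixed
order, and Koymans, Pagano, and Shusterman \cite{KPS} and Shen
\cite{Shen} obtain 100\% among quadratic characters.  Closest to our
subject is the work of Sawin \cite{Saw} on the characters to a
squarefree modulus.  He evaluates the mean of $L(\chi,1/2)^r$ when
$q>r^24^{r-1}$, and his one-level density theorem gives a proportion
of non-vanishing for $L(\chi,1/2)$ which tends to 1 as $q\to\infty$.
We know of no earlier result giving a positive proportion for a
general $\pi$ of large rank over a fixed field.

In this paper we prove the prediction for every $\pi$ on
$\mathrm{GL}_r$ over $\Fq(t)$, with no condition on its ramification,
for each fixed $q>r^24^{r-1}$.  For prime conductors we save a power
in the number of exceptions.  For Artin representations of any
dimension and prime conductors, we prove the prediction for
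\emph{every} $q$.  It follows that an abelian variety of dimension $g$
has rank $o(|P|)$ over the $P$-th cyclotomic function field if
$q>g^216^g$, or if it is isotrivial.  Precise statements will be found
in Theorems~\ref{thm:order}, \ref{thm:density}, \ref{thm:artin}, and
\ref{thm:ranks}.  The case of small $q$ and infinite monodromy is not
settled here.

\subsection{}
Both proofs rest on the fact that a zero of one twist is shared by its
Galois conjugates, and that most characters have very many conjugates.
In Sections~\ref{s:prog} and \ref{s:general} we average a mollified
$L$-value over the conjugates, as in \cite{Roh} and \cite{Chi}.  This
requires an estimate in arithmetic progressions, for which we use
Sawin's compactification and his observation that its relevant
singularities are isolated.  His bounds on Betti numbers are replaced
by a degeneration argument which allows wild ramification.

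In Sections~\ref{s:aux} and \ref{s:artin} we select a single
conjugate, a small power of the Teichm\"uller character, and study it
$p$-adically.  Galois conjugation and Stickelberger's theorem were
used together by Ulmer \cite{U2} to keep certain Weil numbers out of
the new parts of Fermat Jacobians.  In our situation valuations alone
do not exclude a zero, but they show that the $L$-values for all
conductors are specializations of one convergent series of Witt
vectors.  Its coefficients lift power sums of the kind studied by Goss
and Sinnott \cite{GS} and, in several variables, by Pellarin
\cite{Pel}.  To see that the series is not zero we produce one
non-vanishing twist by the method of Mazur and Rubin \cite{MR}.

\section{Twisted $L$-functions}

\subsection{}\label{ss:notation}
Fix a finite field $\Fq$ of characteristic $p$ and put $K=\Fq(t)$.
The letters $f$, $g$, $M$, and $P$ denote monic polynomials, $P$ being
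irreducible, and $|f|=q^{\deg f}$.  We write $\tau_r$ for the $r$-fold
divisor function and $\tau=\tau_2$.  We use freely that
$\tau_r(f)\le|f|^{o(1)}$, and likewise for integers.

Choose a prime $\ell\neq p$ and identify $\Qbar_\ell$ with $\C$.  By a
\emph{representation} we mean a continuous homomorphism
$\rho:\gal(K^{\mathrm{sep}}/K)\to\mathrm{GL}_r(\Qbar_\ell)$,
unramified outside a finite set of places $S$ containing $\infty$,
such that the eigenvalues of the geometric Frobenius $\Fr_P$ have
absolute value 1 for $P\notin S$.  By Lafforgue's theorem \cite{Laf},
the twisted $L$-functions of a unitary cuspidal $\pi$ are those of
such a $\rho$.

A Dirichlet character $\chi$ of $(\Fq[t]/M)^\times$ will be identified
with the Galois character sending $\Fr_P$ to $\chi(P)$; it is at worst
tamely ramified at $\infty$.  From now on $L$-functions are written in
the variable $u=q^{-s}$, so that $L(\rho\tensor\chi,u)$ is a rational
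function.  We fix $u_0\in\C$ with $|u_0|=q^{-1/2}$, the case of most
interest being the central point $u_0=q^{-1/2}$.  Constants may depend
on $q$, $\rho$, $S$, and $u_0$.

\subsection{}\label{ss:reduction}
The Euler factors of $L(\rho\tensor\chi,u)$ have neither zeroes nor
poles in $|u|<1$ \cite[1.8.1]{WeilII}.  So the order of vanishing at
$u_0$ is unchanged if finitely many of them are omitted, and it is
additive over the irreducible constituents of $\rho$.  Twisting $\rho$
by a character of $\gal(\Fqbar/\Fq)$ merely moves $u_0$.  In proving
our theorems we may therefore assume that $\rho$ is irreducible with
determinant of finite order \cite[1.3.4]{WeilII}.  The characteristic
polynomials of the $\rho(\Fr_P)$ then have coefficients in a number
field $E$ \cite[VII.6]{Laf}.

\begin{lemma}\label{lem:conj}
For such a $\rho$ there is a positive integer $c$ with the following
property.  If $\chi$ has order $d$, $k$ is prime to $d$, and
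$k\equiv1\pmod{\gcd(c,d)}$, then $L(\rho\tensor\chi,u)$ and
$L(\rho\tensor\chi^k,u)$ vanish to the same order at $u_0$.
\end{lemma}

\begin{proof}
The field $E(u_0)$ is finitely generated, so its intersection with
$\Q(\mu_\infty)$ lies in some $\Q(\mu_c)$.  Hence some automorphism of
$E(u_0,\mu_\infty)$ fixes $E(u_0)$ and raises the elements of $\mu_d$
to the $k$-th power.  Up to finitely many Euler factors, it carries
the first $L$-function to the second.
\end{proof}

\section{Sums over arithmetic progressions}\label{s:prog}

\subsection{}\label{ss:coeffs}
Let $U\subset\A^1$ be a non-empty open set and let $\FF$ be a lisse
$\Qbar_\ell$-sheaf of rank $r$ on $U$, pure of weight 0.  Let $a(f)$
be the multiplicative function such that $\sum_ia(P^i)u^i$ is
$\det(1-u\Fr_P|\FF)^{-1}$ for $P\in U$ and is 1 for $P\notin U$.  Put
$$B=r2^{r-1}.$$
In this section all cohomology is taken over $\Fqbar$.

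\begin{prop}\label{prop:prog}
Suppose that $H^2_c(U,\FF)=0$ and let $h=\dim H^1_c(U,\FF)$.  Let $M$
be squarefree of degree $n\ge2$ with all its roots in $U$, and let $x$
be prime to $M$.  Then
$$\sum_{m\ge n}q^{-m/2}
\Biggl|\sum_{\substack{\deg f=m\\ f\equiv x\bmod M}}a(f)\Biggr|
\le2^{h+2}B^nq^{(1-n)/2}.$$
\end{prop}

We will let the class $x$ degenerate to 0.  The facts we need about
nearby and vanishing cycles (the semistable case, perversity, and the
K\"unneth formula) are in \cite[\S\S3--4]{Ill}.  The following lemma
deals with the points at infinity.

\begin{lemma}\label{lem:nearby}
Let $T$ be a scheme of finite type over $\Fqbar$, let
$\mu_1,\dots,\mu_n$ be functions on $T$, and let $\HH$ be a
constructible sheaf on $T$ which is zero wherever some $\mu_a$ is.
For disjoint non-empty finite sets $I_1,\dots,I_n$, let $V$ be the
$T$-scheme with coordinates $\lambda$ and $y_i$ defined by
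$$\prod_{i\in I_a}y_i=\lambda\mu_a\qquad(1\le a\le n).$$
Then the nearby cycles along $\lambda=0$ of the pull-back of $\HH$ to
$V$ vanish above every point of $T$ at which $\HH$ is zero.
\end{lemma}

\begin{proof}
We use induction on the sum of the $|I_a|$ for which $\mu_a$ is not
the constant 1.  If the sum is empty, $V$ is the product of $T$ with a
family over the $\lambda$-line, and the K\"unneth formula applies.
Suppose that $\mu_a\neq1$.  If $|I_a|=1$ we may eliminate the $a$-th
equation together with its variable.  Otherwise write this equation as
$yy'=\lambda\mu_a$, where $y$ is one of the variables and $y'$ is the
product of the others.  Define $\tilde V\subset V\times\P^1$ by
$$\xi'y=\xi\mu_a,\qquad \xi y'=\xi'\lambda,$$
where $[\xi:\xi']$ are coordinates on $\P^1$.  The map $\tilde V\to V$
is proper and is an isomorphism where $\mu_a\neq0$.  So our sheaf on
$V$ is the derived direct image of its pull-back, and it suffices to
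prove the vanishing on $\tilde V$.

The chart $\xi'=1$ has the same shape as $V$, with $a$-th equation
$\xi y'=\lambda$.  The chart $\xi=1$ has the same shape over the base
$\{\xi'y=\mu_a\}\subset T\times\A^2$, with $a$-th equation
$y'=\lambda\xi'$, and the pull-back of $\HH$ is zero where $\xi'=0$.
The inductive hypothesis applies to both charts.
\end{proof}

\subsection{A family of progressions}
Let $\theta_1,\dots,\theta_n$ be the roots of $M$ and put
$x_a=x(\theta_a)\neq0$.  Fix $m\ge n$, put $D=m-n$, and consider
$$Y=\Bigl\{(z,\lambda)\in U^m\times\A^1\ \Big|\
\prod_{i=1}^m(\theta_a-z_i)=\lambda x_a\text{ for }1\le a\le n\Bigr\}$$
with its projection $\phi$ to the $\lambda$-line.  The symmetric group
$\Sy_m$ acts, and we set
$$\RR^i=(R^i\phi_!\FF^{\boxtimes m})^{\Sy_m}.$$
The sheaf of $\Sy_m$-invariants in the direct image of
$\FF^{\boxtimes m}$ on the space of monic polynomials has trace
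function $a(f)$.  So the inner sum in Proposition~\ref{prop:prog} is
the alternating sum of the traces of Frobenius on the stalks
$\RR^i_1$.  The bounds on these stalks that follow are geometric, and
they are valid for any data $U$, $\FF$, $\theta_a$, $x_a$ over
$\Fqbar$ with $H^2_c(U,\FF)=0$.

In $\A^m\times\A^1$ our $n$ equations define a finite flat cover of an
affine space of dimension $D+1$.  Thus they define a complete
intersection, as do their fibers, which have dimension $D$.  A lisse
sheaf on a complete intersection, shifted by the dimension, is
perverse.  Since the fibers of $\phi$ are affine, Artin's theorem
\cite[4.1]{BBD} gives $\RR^i=0$ for $i<D$.

Let $\overline Y\subset(\P^1)^m\times\A^1$ be defined by the equations
$$\prod_i(\theta_az_i''-z_i')=\lambda x_a\prod_iz_i'',
\qquad z_i=[z_i':z_i''],$$
and let $\GG$ be the extension by zero of $\FF^{\boxtimes m}$ from $Y$
to $\overline Y$.

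\subsection{The fibers with $\lambda\neq0$}\label{ss:nonzero}
Consider a point of $\overline Y$ with $\lambda\neq0$ at which $n$ of
the coordinates, say $z_1,\dots,z_n$, are distinct points of $U$.  We
may replace these by the \'etale local coordinates
$y_a=\lambda^{-1}\prod_{i\le n}(\theta_a-z_i)$, and then $\lambda$
disappears from the equations.  Up to tensoring with a lisse sheaf,
$\GG$ depends only on $z_{n+1},\dots,z_m$.  Hence $\GG$ is locally
acyclic over the $\lambda$-line at this point.

The remaining points of a given fiber form a closed subset.  It lies
in $\A^m$, because if some $z_i=\infty$ then the equations force every
$\theta_a$ to be among the coordinates.  Being proper and affine, this
subset is finite.  Near it $\GG[D+1]$ is perverse, since extension by
zero along an affine open immersion preserves perversity.  The
vanishing cycles of $\GG[D]$ are therefore perverse with finite
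support, which means that those of $\GG$ are concentrated in degree
$D$.  If $\overline\eta$ is a geometric generic point of the line, it
follows that
\begin{equation}\label{eq:special}
\RR^D_1\hookrightarrow\RR^D_{\overline\eta}
\qquad\text{and}\qquad
\RR^i_1\cong\RR^i_{\overline\eta}\quad\text{for }i>D+1.
\end{equation}

\subsection{The fiber with $\lambda=0$}
Put $N=h+(r-1)n$.  We claim that
\begin{equation}\label{eq:generic}
\RR^i_{\overline\eta}=0\quad\text{for }i\neq D
\qquad\text{and}\qquad
\dim\RR^D_{\overline\eta}=r^n\binom ND.
\end{equation}
We compute $\RR^i_{\overline\eta}$ as
$H^i(\overline Y_0,R\Psi\GG)^{\Sy_m}$.  At a point of $\overline Y_0$
the sets $I_a=\{i\mid z_i=\theta_a\}$ are non-empty.  Let $J$ be the
set of remaining indices, and let $\mu$ be the product of the
functions $1/z_j$ over those $j\in J$ with $z_j=\infty$ at the point.
For $i\in I_a$ take $y_i=\theta_a-z_i$, multiplying one of these for
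each $a$ by a suitable unit.  Together with the $z_j$ for $j\in J$
these are \'etale local coordinates, in which the equations read
$\prod_{i\in I_a}y_i=\lambda\mu$.  Up to a lisse factor, $\GG$ depends
only on the $z_j$, and it vanishes where $\mu$ does.
Lemma~\ref{lem:nearby} now shows that $R\Psi\GG$ vanishes outside
$U^m$.

Inside $U^m$ we have $\mu=1$, and the family is locally a fiber
product of $n$ semistable families.  On the stratum
$(U\setminus\{\theta_1,\dots,\theta_n\})^J$ determined by the sets
$I_a$ we thus have
$$R^b\Psi\GG=\GG\tensor\textstyle\bigwedge^b
\bigl(\St(I_1)\oplus\cdots\oplus\St(I_n)\bigr).$$
Here $\St(I_a)$ is the constant sheaf spanned by the Kummer classes of
the functions $\theta_a-z_i$ for $i\in I_a$, subject to the one
relation that their sum is zero.  It affords the standard
representation of the symmetric group of $I_a$.

The only non-zero compactly supported cohomology group of $\FF$ on
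$U\setminus\{\theta_1,\dots,\theta_n\}$ is the one in degree 1.  Call
it $H$; its dimension is $h+rn$.  The strata with $|I_a|=k_a$
therefore contribute to the invariant cohomology the spaces
$$\textstyle\bigwedge^{m-\sum k_a}H\tensor\bigotimes_a
\bigl(\FF_{\theta_a}^{\tensor k_a}\tensor
\bigwedge^{b_a}\St(I_a)\bigr)^{\Sy_{k_a}}
\qquad(0\le b_a<k_a),$$
in total degree $m-\sum k_a+\sum b_a\le D$.  This proves the first
half of \eqref{eq:generic}.

For the second half we compute the Euler characteristic.  If
$\sigma\in\Sy_k$, then $\det(1-\sigma|\St)$ is $k$ when $\sigma$ is a
$k$-cycle and is 0 otherwise.  A $k$-cycle has trace $r$ on
$\FF_{\theta_a}^{\tensor k}$.  So for each $k_a\ge1$, the alternating
sum over $b_a$ of the dimensions of the $a$-th factor is $r$.  Hence
$(-1)^D\dim\RR^D_{\overline\eta}$ is the coefficient of $u^m$ in
$$(1-u)^{h+rn}\Bigl(\frac{ru}{1-u}\Bigr)^n=(ru)^n(1-u)^N,$$
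as claimed.

\subsection{Proof of Proposition~\ref{prop:prog}}
By \eqref{eq:special} and \eqref{eq:generic}, $\RR^i_1=0$ unless $i=D$
or $D+1$, and
\begin{equation}\label{eq:middle}
\dim\RR^D_1\le r^n\binom ND.
\end{equation}
The sheaf $\RR^{D+1}$ has finite support, and the Leray spectral
sequence gives an exact sequence
$$H^{D+1}_c(\phi^{-1}\Gm,\FF^{\boxtimes m})^{\Sy_m}\to
H^0_c(\Gm,\RR^{D+1})\to H^2_c(\Gm,\RR^D).$$
The last term has dimension at most $r^n\binom ND$.  To bound the
first, pass to the coordinate $\tilde t=1/(\theta_n-t)$ on
$U\setminus\{\theta_n\}$.  Then $\phi^{-1}\Gm$ is defined in
$(U\setminus\{\theta_n\})^m$ by
$$\prod_i(\tilde\theta_a-\tilde z_i)
=(\theta_n-\theta_a)^{-m}x_a/x_n\qquad(1\le a\le n-1).$$
This is the fiber at 1 of a family of the same kind, with $n-1$, $h+r$,
and $D+1$ in place of $n$, $h$, and $D$.  Applying \eqref{eq:middle}
to it, we find that
$$\dim\RR^D_1+\dim\RR^{D+1}_1\le
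2r^n\binom ND+r^{n-1}\binom{N+1}{D+1}.$$
The sum of the right-hand side over $D$ is at most
$4r^n2^N=2^{h+2}B^n$.  By \cite[3.3.1]{WeilII}, the eigenvalues of
Frobenius on these stalks have absolute value at most
$q^{(D+1)/2}=q^{m/2}q^{(1-n)/2}$, and the proposition follows.  \qed

\section{Twists of arbitrary representations}\label{s:general}

\subsection{}
Let $\rho$ be a representation of dimension $r$ as in
\ref{ss:notation}, and put
$$\beta=\beta(r,q)=
\max\Bigl(\frac23,\ \frac12+\log_q\bigl(r2^{r-1}\bigr)\Bigr).$$
Thus $\beta<1$ exactly when $q>r^24^{r-1}$.  We factor each modulus as
$M=M_1M_2$, where $M_1$ is the product of the primes outside $S$ which
divide $M$ exactly once.

\begin{thm}\label{thm:order}
For every $\epsilon>0$ there is a constant $C$ such that
$L(\rho\tensor\chi,u_0)\neq0$ whenever $\chi$ has conductor $M$ and
order at least $C|M_1|^{\beta+\epsilon}|M_2|^{r+2}$.
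\end{thm}

\begin{thm}\label{thm:density}
Suppose that $q>r^24^{r-1}$.
\begin{enumerate}
\item The number of characters $\chi$ modulo a prime $P$ such that
  $L(\rho\tensor\chi,u_0)=0$ is $O_\epsilon(|P|^{\beta+\epsilon})$.
\item Among all primitive Dirichlet characters with conductor of
  degree $n$, the proportion such that $L(\rho\tensor\chi,u_0)=0$
  tends to 0 as $n\to\infty$.
\end{enumerate}
\end{thm}

\begin{rems}
\hfill
\begin{enumerate}
\item The condition on $q$ involves neither the characteristic nor the
  conductor of $\rho$.  It is empty for $r=1$, and it reads $q>16$,
  $q>144$, and $q>1024$ for $r=2$, 3, and 4.
\item By \ref{ss:reduction}, $r$ may be replaced by the largest
  dimension of an irreducible constituent of $\rho$.  In particular,
  the theorems give simultaneous non-vanishing for any finite set of
  representations of dimension at most $r$.
\end{enumerate}
\end{rems}

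\subsection{Proof of Theorem~\ref{thm:order}}
We take $\rho$ as in \ref{ss:reduction}, $c$ as in
Lemma~\ref{lem:conj}, $\epsilon\le1/3$, and $C\ge c$.  Suppose that
$\chi$ satisfies the hypothesis and that $L(\rho\tensor\chi,u_0)=0$.
Write $\chi=\chi_1\chi_2$ with $\chi_i$ of conductor $M_i$, let $d$,
$d_1$, and $d_2$ be the orders of the three characters, and put
$n=\deg M_1$.  Since $d\le|M_1||M_2|$ we have $q^n\ge C$, so it is
enough to reach a contradiction for large $n$.  The terms $o(n)$ below
are uniform in $\chi$.

Put $c'=\gcd(d,cd_2)$.  For $x\in(\Fq[t]/M_1)^\times$ let $w(x)$ be
the average of $\chi_1(x)^k$ over those $k\in(\Z/d\Z)^\times$ with
$k\equiv1\pmod{c'}$, and extend $w$ by zero.  Working one prime factor
of $d$ at a time, we see that $w(x)=0$ unless $\chi_1(x)^{c'}$ has
squarefree order $e$ prime to $c'$, in which case
$|w(x)|=1/\varphi(e)$.  Therefore
\begin{equation}\label{eq:w}
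|w|\le\sum_{e|d_1}\frac{\mathbf 1_{\Gamma_e}}{\varphi(e)},
\qquad\Gamma_e=\ker\chi_1^{c'e},\qquad|\Gamma_e|\le eX,
\end{equation}
where $X=c'q^n/d_1$.  Note that
$\sum_{e|d_1}e/\varphi(e)\le q^{o(n)}$.  Since $X\le cd_2^2q^n/d$ and
$d_2\le|M_2|$, the hypothesis gives
\begin{equation}\label{eq:X}
X|M_2|^r\le q^{(1-\beta-\epsilon)n}.
\end{equation}

Let $\FF$ be the sheaf attached to $\rho\tensor\chi_2$ on the largest
open $U\subset\A^1$ where it is unramified.  Let $a(f)$ be as in
\ref{ss:coeffs} and let $b(f)$ be its Dirichlet inverse.  Both are
bounded by $\tau_r(f)$.  For $k$ as above we have
$\chi^k=\chi_1^k\chi_2$, so $L(\FF\tensor\chi_1^k,u_0)=0$ by
Lemma~\ref{lem:conj}.  We multiply by
$\sum_{\deg g\le\epsilon n}b(g)\chi_1(g)^ku_0^{\deg g}$ and average
over $k$, obtaining
\begin{equation}\label{eq:zero}
\sum_{m\ge0}\ \sum_{\deg f=m}\ \sum_{\deg g\le\epsilon n}
a(f)b(g)w(fg)u_0^{\deg fg}=0.
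\end{equation}
The sum over $m$ is finite because the $L$-functions involved are
polynomials.

Consider first the terms with $\deg f\ge n$.  If $H^2_c(U,\FF)\neq0$
then $\FF$, being irreducible, is geometrically constant of rank 1.
In that case $U=\A^1$, the $L$-functions have degree less than $n$,
and these terms contribute nothing.  Otherwise
Proposition~\ref{prop:prog} applies.  The Grothendieck-Ogg-Shafarevich
formula gives $h\le r\deg M_2+O(1)$, so $2^h=O(|M_2|^r)$.  Summing
over $g$ and over the class of $fg$ modulo $M_1$, we bound the
contribution by
$$q^{\epsilon n/2+o(n)}\cdot X\cdot|M_2|^rB^nq^{-n/2}
\le q^{-\epsilon n/2+o(n)},$$
by \eqref{eq:w}, \eqref{eq:X}, and the inequality
$B\le q^{\beta-1/2}$.

Next group the terms with $\deg f<n$ according to the product $F=fg$.
The coefficient of $w(F)u_0^{\deg F}$ is 1 if $F=1$, it is 0 if
$0<\deg F\le\epsilon n$ or $\deg F>4n/3$, and it is always at most
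$\tau_{2r}(F)$ in absolute value.  For $\epsilon n<m\le4n/3$, let
$N_{m,e}$ be the number of monic polynomials of degree $m$ whose class
lies in $\Gamma_e$.  Choose an integer $k$ with $2n/3\le km\le4n/3$;
then $k\le4/(3\epsilon)$.  A product of $k$ of these polynomials again
has its class in $\Gamma_e$, and each product arises in at most
$q^{o(n)}$ ways.  Since $X\le q^{(1/3-\epsilon)n}$, we get
$$N_{m,e}^k\le q^{o(n)}eX\max(1,q^{km-n})
\le eXq^{km/2-n/3+o(n)}\le eq^{km/2-\epsilon n+o(n)}.$$
Thus $N_{m,e}q^{-m/2}\le eq^{-3\epsilon^2n/4+o(n)}$, and by
\eqref{eq:w} the terms with $F\neq1$ contribute $o(1)$.  The left side
of \eqref{eq:zero} is therefore $1+o(1)$, which is the desired
contradiction.  \qed

\subsection{Proof of Theorem~\ref{thm:density}}
A finite abelian group $G$ of exponent $\lambda$ has at most
$d|G|/\lambda$ characters of order $d$.  Hence it has at most
$\tau(\lambda)Y|G|/\lambda$ characters of order at most $Y$.  For a
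prime modulus $G$ is cyclic, and part (1) follows from
Theorem~\ref{thm:order}.

For $n\ge2$ there are $(1-1/q)^2q^{2n}$ primitive characters with
conductor of degree $n$, and at most $q^n$ with a given conductor.  In
part (2) we may therefore discard $o(q^n)$ conductors.  As $M$ runs
over the monic polynomials of degree $n$, the mean of $\deg M_2$ is
$O(1)$, and the mean of
$$\Delta(M)=\sum_{\substack{P,P'|M\\P\neq P'}}\gcd(\deg P,\deg P')$$
is at most $\sum_{i,j\le n}\gcd(i,j)/ij\le(1+\log n)^3$.  So we may
assume that $\deg M_2+\Delta(M)\le\sqrt n$.  A product of positive
integers divided by their least common multiple is at most the product
of their pairwise greatest common divisors, and
$\gcd(q^i-1,q^j-1)=q^{\gcd(i,j)}-1$.  It follows that
$G=(\Fq[t]/M)^\times$ satisfies $|G|/\lambda\le q^{\sqrt n}$.  By
Theorem~\ref{thm:order}, at most $q^{(\beta+\epsilon)n+o(n)}$
characters of conductor $M$ give a vanishing twist.  This is $o(q^n)$
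if $\epsilon<1-\beta$.  \qed

\section{One non-vanishing twist}\label{s:aux}

\subsection{}
In this section and the next, $q$ is arbitrary.  By a \emph{Weil
number} we mean an algebraic integer all of whose complex conjugates
have absolute value $q^{1/2}$.  The argument below follows the pattern
of \cite{MR}: one set of primes cuts down a Selmer group, and a second
set, invisible to it, supplies the required character.

\begin{prop}\label{prop:aux}
Let $\rho$ be irreducible with finite image and let $\alpha$ be a Weil
number.  Then there is a Dirichlet character $\eta$ of squarefree
conductor, with any prescribed restriction to $\Fq^\times$, such that
$L(\rho\tensor\eta,\alpha^{-1})\neq0$.
\end{prop}

\subsection{}
Choose a prime outside $S$ of large degree, and a character modulo
this prime which has the prescribed restriction and order greater than
2.  We replace $\rho$ by its twist by this character and add the prime
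to $S$.  Some inertia element now acts by a scalar $\zeta$ with
$\zeta^2\neq1$.  It will suffice to find a prime $\ell\nmid p(q-1)$
and a Galois character $\eta$ with $\eta^\ell=1$, locally trivial at
$\infty$, such that $L(\rho\tensor\eta,\alpha^{-1})\neq0$.  Indeed,
such an $\eta$ is a Dirichlet character of squarefree conductor which
is trivial on $\Fq^\times$.

Since $\rho$ and $\alpha$ are defined over a number field, we are free
to choose $\ell$ anew.  Take it large and split completely in that
field.  Let $T$ be a $\Z_\ell$-lattice in the twist of $\rho$ by the
character of $\gal(\Fqbar/\Fq)$ which sends $\Fr$ to $\alpha^{-1}$.
Put $W=T/\ell T$ and $W^*=\Hom(W,\mu_\ell)$.  These modules are
absolutely irreducible, and the field $K'=K(W,\mu_\ell)$ has degree
prime to $\ell$ over $K$.  An element $\gamma\in\gal(K'/K)$ acts by
$\zeta$ on $W$, by $\zeta^{-1}$ on $W^*$, and trivially on $\mu_\ell$.
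In particular $W\not\cong W^*$.

For $v\in S$, an element of the decomposition group which lies in
$\ker\rho$ and has degree $m>0$ acts on $W$ and $W^*$ by $\alpha^{-m}$
and $(\alpha/q)^m$.  For large $\ell$ neither scalar is 1 modulo
$\ell$.  Local duality and the local Euler characteristic formula then
show that $H^i(K_v,W)=H^i(K_v,W^*)=0$ for all $i$.  The same is true
at the places outside $S$ with Frobenius $\gamma$, which we call
\emph{silent}.

Let $U=\P^1\setminus S$, as a scheme over $\Fq$.  By global duality
and the global Euler characteristic formula, $H^1(U,W)$ and
$H^1(U,W^*)$ have the same dimension $s$.  The first of these groups
injects into $H^1(U_{\Fqbar},W)$, whose dimension is independent of
$\ell$ by the Grothendieck-Ogg-Shafarevich formula.  We may thus
assume that $\ell>rs$.

\subsection{}
Choose bases $e_1,\dots,e_s$ and $e_1^*,\dots,e_s^*$ of these two
groups.  Restriction to $K'$ is injective on $H^1$, and the bases
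define a homomorphism $\gal(K^{\mathrm{sep}}/K')\to W^s\oplus W^{*s}$
whose image is a Galois submodule.  It is surjective, because a proper
submodule would yield a linear relation among the $e_i$ or among the
$e_i^*$.  Fix $w\in W$ and $w^*\in W^*$ which pair non-trivially.  By
Chebotarev's theorem there is a set $Q=\{v_1,\dots,v_s\}$ of places of
$U$, split completely in $K'$, with Frobenius elements $F_k$ such that
$$e_i(F_k)=\delta_{ik}w\qquad\text{and}\qquad
e_i^*(F_k)=\delta_{ik}w^*.$$
Let $\sigma_k$ generate the tame inertia at $v_k$.  For
$\varepsilon\in\Fl$ define
$$D_\varepsilon:H^1(U\setminus Q,W)\to W^s,\qquad
x\mapsto\bigl(x(\sigma_k)-\varepsilon x(F_k)\bigr)_k.$$

We claim that some $D_\varepsilon$ is injective.  The minors of
$D_\varepsilon$ have degree at most $rs<\ell$ in $\varepsilon$, so it
is enough to prove injectivity when $\varepsilon$ is an indeterminate.
Suppose that $x_0+\varepsilon x_1+\cdots$ is in the kernel, with
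$x_0\neq0$.  Then $x_0$ is unramified at $Q$, say $x_0=\sum c_ie_i$,
and $x_1(\sigma_k)=x_0(F_k)=c_kw$.  The local invariants of
$x_1\cup e_k^*$ vanish away from $v_k$, and the invariant at $v_k$ is
a non-zero multiple of $c_k$.  The reciprocity law forces $c_k=0$ for
all $k$, a contradiction.  Fix $\varepsilon$ with $D_\varepsilon$
injective.

\subsection{}
Next we construct $\psi\in H^1(K,\Fl)$ which is locally trivial at
$S$, satisfies $\psi(F_k)=1$ and $\psi(\sigma_k)=\varepsilon$, and is
otherwise ramified only at a finite set $Q'$ of silent places.  Let
$\mathcal E$ be the group of $(S\cup Q)$-units of $K$.  The ring of
$(S\cup Q)$-integers has class number one.  By class field theory, a
class unramified outside $S\cup Q\cup Q'$ is therefore the same thing
as a homomorphism
$$\prod_{v\in S\cup Q}K_v^\times\times\prod_{v\in Q'}\O_v^\times\to\Fl$$
which kills $\mathcal E$.  So it suffices to choose $Q'$ such that
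$\mathcal E/\mathcal E^\ell$ injects into
$\prod_{v\in Q'}\O_v^\times/\O_v^{\times\ell}$.

If $z\in\mathcal E$ is not an $\ell$-th power, then it is not one in
$K'$.  Hence $\gamma$ has an extension to $K'(z^{1/\ell})$ which moves
one $\ell$-th root of $z$, and so all of them, since $\gamma$ fixes
$\mu_\ell$.  A place with this Frobenius is silent, and $z$ is not an
$\ell$-th power there.  Finitely many such places make up $Q'$.

\subsection{Proof of Proposition~\ref{prop:aux}}
Let $\eta=\zeta_\ell^\psi$, with values in $\Z_\ell[\zeta_\ell]$, and
let $U'=U\setminus(Q\cup Q')$.  Suppose that
$L(\rho\tensor\eta,\alpha^{-1})=0$.  Then Frobenius has eigenvalue 1
on $H^1(U'_{\Fqbar},T\tensor\eta)\tensor\Q$, and so
$H^1(U',T\tensor\eta)\neq0$.  A class in this group which is not
divisible by $\lambda=\zeta_\ell-1$ reduces to a non-zero class
$x\in H^1(U',W)$.  Because $Q'$ is silent, $x$ lies in
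$H^1(U\setminus Q,W)$.

Modulo $\lambda^2$, the module $T\tensor\eta$ is
$W\tensor\Fl[\lambda]/(\lambda^2)$ with the action twisted by
$1+\lambda\psi$.  Since $x$ lifts to this module, $\psi\cup x=0$.  At
$v_k$ the cup product is a non-degenerate alternating form on the
plane $H^1(K_{v_k},\Fl)$, and so
$\psi(F_k)x(\sigma_k)-\psi(\sigma_k)x(F_k)=0$.  This says that
$D_\varepsilon x=0$, contrary to the choice of $\varepsilon$.  \qed

\section{Twists of Artin representations}\label{s:artin}

\subsection{}
We say that $\rho$ has \emph{finite monodromy} if its restriction to
$\Fqbar(t)$ has finite image.  The \emph{index} of a character modulo
$P$ is $|P|-1$ divided by its order.

\begin{thm}\label{thm:artin}
Let $q$ be any prime power and let $\rho$ be a representation with
finite monodromy.
\begin{enumerate}
\item There is a $\delta>0$ such that, for every prime $P$ of
  sufficiently large degree $n$, we have $L(\rho\tensor\chi,u_0)\neq0$
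  for all $\chi$ modulo $P$ of index at most $n^\delta$.
\item For every $b>0$ and every prime $P$ of degree $n\ge2$,
$$\sum_{\chi\bmod P}\ord_{u=u_0}L(\rho\tensor\chi,u)
=O_b\bigl(|P|(\log n)^{-b}\bigr).$$
  In particular, the proportion of $\chi$ modulo $P$ with
  $L(\rho\tensor\chi,u_0)=0$ tends to 0 as $n\to\infty$.
\end{enumerate}
\end{thm}

\subsection{}
We again take $\rho$ irreducible with determinant of finite order.  It
then has finite image, because some power of a Frobenius element
centralizes the image and so is a scalar.  Every zero of a twist on
the circle $|u|=q^{-1/2}$ is the inverse of a Weil number, so we may
assume that $\alpha=u_0^{-1}$ is one.

Let $\nu$ be the valuation of $\Qbar_p$ with $\nu(q)=1$.  Since
$\alpha\overline\alpha=q$, we can choose an embedding
$\Qbar\subset\Qbar_p$ for which
$$\nu(\alpha)\le1/2.$$
Identify the residue field of $\Qbar_p$ with $\Fqbar$, and let
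$\omega$ be the Teichm\"uller character, with $\omega(0)=0$.  For
$\theta\in\Fqbar$ put $\omega_\theta(f)=\omega(f(\theta))$.  This
generates the group of characters modulo the minimal polynomial of
$\theta$.  We enlarge $S$ to contain the prime $t$, and define $a(f)$
as in \ref{ss:coeffs} using $\rho$ and $U=\P^1\setminus S$.

\begin{lemma}\label{lem:val}
There is a constant $C_1$ with the following property.  Let
$\theta_1,\dots,\theta_s\in\Fqbar$, let $j_1,\dots,j_s$ be positive
integers, and put $\eta=\prod\omega_{\theta_i}^{j_i}$ and
$\Delta=C_1\sum\log(2j_i)$.  Then
$$\nu\Bigl(\sum_{\deg f=m}a(f)\eta(f)\Bigr)\ge m-\Delta
\quad\text{for all }m,\qquad
\ord_{u=u_0}L(\rho\tensor\eta,u)\le2\Delta.$$
\end{lemma}

\begin{proof}
Let $P$ run over the distinct minimal polynomials of the $\theta_i$
which are not in $S$, and let $\eta_P$ be the component of $\eta$
modulo $P$.  The series $\sum a(f)\eta(f)u^{\deg f}$ is equal to
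$\prod(1-\alpha_ku)$, possibly divided by a factor $1-q\zeta u$ with
$\zeta$ a root of unity.  Each $\alpha_k$ is a Weil number or a root
of unity, so $\nu(\alpha_k)\le1$.  Both assertions will therefore
follow from the inequality $\sum(1-\nu(\alpha_k))\le\Delta$.

Since $\eta$ is tame, the number of $\alpha_k$ is
$r\sum\deg P+O(1)$.  The product formula for the constant in the
functional equation \cite{Del} gives
$$\sum\nu(\alpha_k)=r\sum_P\nu(G(\eta_P))+O(1),$$
where $G(\eta_P)=\sum_{x\neq0}\eta_P(x)\psi_P(x)$ and $\psi_P$ is a
non-trivial additive character modulo $P$.  Indeed, at a place in $S$
there are only finitely many possibilities for the local constant up
to roots of unity.  (If $\eta_P$ is trivial then $G(\eta_P)=-1$, in
agreement with the fact that the missing Euler factor contributes
$r\deg P$ roots of unity.)

Write $\eta_P=\omega_\theta^j$ with $P(\theta)=0$ and
$1\le j\le|P|-1$.  By Stickelberger's theorem \cite[\S6.2]{Was},
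$$\deg P-\nu(G(\eta_P))=\frac{s_p(j)}{(p-1)\log_pq},$$
where $s_p$ denotes the sum of the digits in base $p$.  Modulo
$|P|-1$, the integer $j$ is a sum of terms $j_iq^{k_i}$, one for each
$\theta_i$ which is a root of $P$.  The function $s_p$ is subadditive,
and it does not increase when a positive integer is reduced modulo
$|P|-1$ into the range $[1,|P|-1]$.  Thus
$\sum(1-\nu(\alpha_k))\le r\sum s_p(j_i)+O(1)$, as required.
\end{proof}

\subsection{A universal $L$-value}
Let $\O$ be the ring of integers of a finite extension of $\Q_p$ which
contains $\alpha$ and all the $a(f)$, and whose residue field $\kappa$
contains $\Fq$.  Let $R_s$ be the perfect closure of
$\kappa[x_1,\dots,x_s]$, and put
$$\Lambda_s=\W(R_s)\tensor_{\W(\kappa)}\O,$$
where $\W$ denotes Witt vectors.  We write $[z]$ for the Teichm\"uller
lift of $z\in R_s$.  For a tuple $\jj=(j_1,\dots,j_s)$ of positive
integers, set
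$$Z_m(\jj)=\sum_{\deg f=m}a(f)\prod_i[f(x_i)]^{j_i}\in\Lambda_s.$$
Its specialization at $x_i=\theta_i$ is the sum in
Lemma~\ref{lem:val}.  Divisibility in $\Lambda_s$ by a power of a
uniformizer of $\O$ can be tested at the points of $\Fqbar^s$, so
$Z_m(\jj)$ has valuation at least $m-\Delta$.  Thus $Z_m(\jj)u_0^m$
has valuation at least $m/2-\Delta$, and
$$Z(\jj)=\sum_{m\ge0}Z_m(\jj)u_0^m$$
converges $p$-adically in $\Lambda_s[1/p]$.  Its specialization at
$x_i=\theta_i$ is a non-zero multiple of $L(\rho\tensor\eta,u_0)$.

When $s=1$ we write $\Lambda$, $x$, and $Z(j)$.  The substitution
$x\mapsto x^q$ induces an $\O$-linear automorphism $\Phi$ of
$\Lambda$, and since $f(x)^q=f(x^q)$ we have
\begin{equation}\label{eq:frob}
Z(qj)=\Phi(Z(j)).
\end{equation}

\begin{prop}\label{prop:uniform}
There is an integer $w\ge0$ such that $Z(j)\notin p^w\Lambda$ for all
positive integers $j$ prime to $p$.
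\end{prop}

\begin{proof}
It is enough to treat the integers $j\equiv j_0\pmod{q-1}$ for a fixed
$j_0$ with $1\le j_0\le q-1$.

We first show that $Z(j)\neq0$ for some such $j$.  By
Proposition~\ref{prop:aux} there is a non-vanishing twist by a
character $\prod\omega_{\theta_i}^{j_i}$ with
$\sum j_i\equiv j_0\pmod{q-1}$.  Hence $Z(\jj)\neq0$.  The
substitution $x_i\mapsto x^{q^{k_i}}$ sends $Z(\jj)$ to
$Z(\sum j_iq^{k_i})$.  If the $k_i$ increase rapidly enough, it does
not kill a given non-zero element of $R_s$, and so it does not kill
$Z(\jj)$.

Next we interpolate.  Give $R_1$ the $x$-adic absolute value with
$|x|=1/p$, and normalize the absolute value of $\O$ by $|p|=1/p$.  If
$\varpi$ is a uniformizer of $\O$, each element of $\Lambda[1/p]$ is
uniquely a sum $\sum\varpi^i[z_i]$, and
$$\Bigl\|\sum\varpi^i[z_i]\Bigr\|=\max_i|\varpi|^i|z_i|$$
is a multiplicative non-archimedean norm \cite[\S1.4]{FF}.  It is at
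most 1 on $\Lambda$.  Let $\mathbb B$ be the completion of
$\Lambda[1/p]$ for this norm.  If $a(f)\neq0$ then $f(0)\neq0$, so
$\|[f(x)]^{q-1}-1\|\le1/p$.  The $i$-th finite difference at 0 of the
function $k\mapsto Z(j_0+(q-1)k)$ is
$$\sum_{m\ge0}u_0^m\sum_{\deg f=m}a(f)[f(x)]^{j_0}
\bigl([f(x)]^{q-1}-1\bigr)^i.$$
The $m$-th term has norm at most $q^{m/2}p^{-i}$.  It is also an
integral combination of the $Z_m(j)u_0^m$ with $j\le q(i+1)$, so its
norm is at most $q^{-m/2}(i+2)^{O(1)}$.  Taking the geometric mean of
these two bounds, we see that the $i$-th difference has norm
$O(p^{-i/3})$.  A Mahler series whose coefficients decay geometrically
is locally analytic \cite{Ami}.  As $q-1$ is a $p$-adic unit, we
obtain a locally analytic function $\mathcal Z:\Z_p\to\mathbb B$ with
$\mathcal Z(j)=Z(j)$ for all positive $j\equiv j_0\pmod{q-1}$.

Multiplication by $q$ preserves this congruence class.  By
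\eqref{eq:frob} and the first step, $\mathcal Z$ takes non-zero values
arbitrarily near 0.  Its Taylor series at 0 is therefore not zero, and
near 0 the first non-zero term dominates.  So for a fixed large $k$,
the norm $\|Z(q^kj)\|$ is a positive constant as $j$ runs over the
integers prime to $p$ in our class.  If $p^{-w}$ is smaller than this
constant, then $Z(q^kj)\notin p^w\Lambda$.  By \eqref{eq:frob} again,
$Z(j)\notin p^w\Lambda$.
\end{proof}

\begin{prop}\label{prop:smallj}
There is a constant $C_2>0$ such that
$L(\rho\tensor\omega_\theta^j,u_0)\neq0$ whenever $j$ is a positive
integer prime to $p$ and $[\Fq(\theta):\Fq]>(2j)^{C_2}$.
\end{prop}

\begin{proof}
Choose a positive integer $m_0=O(\log2j)$ such that
$Z_m(j)u_0^m\in p^w\Lambda$ for all $m>m_0$.  By
Proposition~\ref{prop:uniform}, the element
$$q^{m_0}\sum_{m\le m_0}Z_m(j)u_0^m
=\sum_{\deg f\le m_0}c_f[f(x)^j],\qquad c_f\in\O,$$
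is not divisible by $q^{m_0}p^w$.  Expand it in a basis of $\O$ over
$\W(\kappa)$.  One of the resulting Witt vectors has a non-zero
component $z$ of some index $i$ with $p^i<q^{m_0}p^w$.  The $i$-th
addition polynomial for Witt vectors is homogeneous of degree $p^i$
when components of index $k$ are given degree $p^k$.  Hence $z$ is a
polynomial in $\kappa[x]$ of degree at most $p^ijm_0\le(2j)^{O(1)}$.

If $L(\rho\tensor\omega_\theta^j,u_0)=0$, then the specialization of
the displayed element at $\theta$ is divisible by $q^{m_0}p^w$.  This
gives $z(\theta)=0$, and so
$[\Fq(\theta):\Fq]\le[\kappa:\Fq]\deg z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:artin} (1)}
Put $N=q^n-1$.  A prime number $l$ modulo which $q$ has order $m$
divides $q^m-1$ and is congruent to 1 modulo $m$.  There are thus at
most $\min(m\log_2q,Y/m)$ such primes up to $Y$.  Summing over the
divisors $m$ of $n$ gives
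\begin{equation}\label{eq:primes}
\#\{l\le Y\text{ prime}:l|N\}\le\tau(n)\sqrt{Y\log_2q}.
\end{equation}

Take $\delta=1/(3C_2)$ and let $\theta$ be a root of $P$.  A character
$\chi$ of index $e$ has order $d=N/e$, and
$\chi=\omega_\theta^{ek_0}$ with $k_0$ prime to $d$.  Let $c$ be as in
Lemma~\ref{lem:conj}.  By \eqref{eq:primes} and the prime number
theorem for arithmetic progressions, if $n$ is large there is a prime
$k\le n^\delta$, not dividing $pN$, with
$k\equiv k_0\pmod{\gcd(c,d)}$.  By Lemma~\ref{lem:conj},
\begin{equation}\label{eq:best}
\ord_{u=u_0}L(\rho\tensor\chi,u)
=\ord_{u=u_0}L(\rho\tensor\omega_\theta^{ek},u).
\end{equation}
The integer $ek$ is prime to $p$.  If $e\le n^\delta$ and $n$ is large,
then $(2ek)^{C_2}<n$, and Proposition~\ref{prop:smallj} shows that
this order is zero.  \qed

\subsection{Proof of Theorem~\ref{thm:artin} (2)}
We may assume that $n$ is large.  By part (1), only characters of
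index $e>n^\delta$ contribute.  By \eqref{eq:best} and
Lemma~\ref{lem:val}, each of them contributes $O(\log e)$.  Put
$$\sigma=\frac{(b+1)\log\log n}{\delta\log n}.$$
For $e>n^\delta$ we have
$$\log e\le\sigma^{-1}n^{-\delta\sigma}e^{2\sigma}
=O\bigl((\log n)^{-b}e^{2\sigma}\bigr).$$
So it suffices to show that the mean of $e^{2\sigma}$ over all
characters modulo $P$ is $O_b(1)$.

This is the mean of $\gcd(j,N)^{2\sigma}$ over $j\in\Z/N\Z$.  When
$2\sigma\le1/8$, the Chinese remainder theorem shows that it equals
$$\prod_{l|N}\Bigl(1+O\Bigl(\frac{l^{2\sigma}-1}{l}\Bigr)\Bigr).$$
Let $Y_0=(2\tau(n)\log_2q)^4$.  Since
$\log\tau(n)=O(\log n/\log\log n)$, we have $\sigma\log Y_0=O_b(1)$.
The primes $l\le Y_0$ therefore contribute
$O_b(\sigma\sum_{l\le Y_0}l^{-1}\log l)=O_b(1)$ to the logarithm of
the product.  For $Y\ge Y_0$ the count in \eqref{eq:primes} is at most
$Y^{3/4}$, so the other primes contribute $O(\sum l^{-7/8})=O(1)$.
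\qed

\section{Ranks over cyclotomic function fields}

\subsection{}
Let $K_P$ be the $P$-th cyclotomic function field, that is, the
abelian extension of $K$ of degree $|P|-1$ cut out by the Dirichlet
characters modulo $P$.  For an abelian variety $A$ over $K$, the degree
of the $L$-function gives the bound $\rk A(K_P)=O(|P|\deg P)$.

\begin{thm}\label{thm:ranks}
Let $A$ be an abelian variety of dimension $g$ over $\Fq(t)$.
\begin{enumerate}
\item If $q>g^216^g$, then $\beta=\beta(2g,q)<1$ and
  $\rk A(K_P)=O_\epsilon(|P|^{\beta+\epsilon})$ for every
  $\epsilon>0$.
\item If $A$ is isotrivial and $q$ is arbitrary, then
  $\rk A(K_P)=O_b(|P|(\log\deg P)^{-b})$ for every $b>0$, as
  $\deg P\to\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\rho$ be the representation on the first cohomology group of $A$,
twisted so that $\Fr_v$ is multiplied by $q^{-\deg v/2}$.  Then
$L(A/K_P,s)$ is the product of the $L(\rho\tensor\chi,q^{1/2-s})$ over
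the characters modulo $P$.  The rank of $A(K_P)$ is at most the order
of vanishing of this product at $s=1$ (\cite{Tate}, \cite{KT}).  Each
factor has degree $O(\deg P)$, so part (1) follows from
Theorem~\ref{thm:density}(1).  If $A$ is isotrivial then $\rho$ has
finite monodromy, and part (2) follows from
Theorem~\ref{thm:artin}(2).
\end{proof}

\subsection{}
We expect the conclusion of Theorem~\ref{thm:density}(2) to hold for
all $q$, but neither of our methods proves this.  The generic Betti
numbers in \eqref{eq:generic} are exact, so a substantial improvement
in Section~\ref{s:prog} would seem to require cancellation among
eigenvalues of Frobenius.  The method of Section~\ref{s:artin} needs
the series $Z(j)$ to converge, and for an ordinary abelian variety the
central point appears to lie on the boundary of its disk of
convergence.

\end{document}
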